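\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{c^{\rm ECH}}

\title{Divisors in symplectic caps and finiteness of ECH capacities over the $c_1$-positive symplectic cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{LN}, tamed capacities of a closed symplectic $4$-manifold were defined by minimizing area over classes of large index, and were studied under the condition $c_1\cdot[\omega]>0$. In this paper, we show that under this condition they bound, up to a shift of index, the ECH capacities of every embedded Liouville domain. In particular these ECH capacities are finite. This proves a conjecture of Beiner, previously known for Weinstein domains. The geometric input holds in every dimension: a compact symplectic manifold with concave boundary contains closed symplectic hypersurfaces along all rational rays near its relative symplectic class. As an application, we show that the contact invariant of a $3$-manifold with a uniruled cap lies in the image of every power of $U$.
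\end{abstract}

\tableofcontents

\section{Introduction}

For a closed connected $3$-manifold $Y$ with a nondegenerate contact form $\alpha$, \cite{Hut} uses the $U$ map on filtered embedded contact homology (ECH) to define
$$c_k(Y,\alpha):=\inf\{L\,|\,U^k\sigma=[\varnothing]\text{ for some }\sigma\in ECH^L(Y,\alpha,0)\}.$$
This extends to degenerate forms by continuity, and to disconnected $Y$ by maximizing $\sum c_{k_i}(Y_i,\alpha)$ over $\sum k_i=k$. A {\bf weak Liouville domain} is a compact exact symplectic $4$-manifold $(W,\omega)$ with a positive contact form $\alpha$ on $\partial W$ such that $d\alpha=\omega|_{\partial W}$. It is a {\bf Liouville domain} if $\alpha$ extends to a primitive of $\omega$. Its ECH capacities are $\cE_k(W):=c_k(\partial W,\alpha)$. They can be infinite, and their finiteness is the hypothesis of the ECH Weyl law \cite{CGHR}.

Now suppose that $W$ lies in a closed connected symplectic $4$-manifold $(X,\omega)$. Beiner \cite[Theorem A]{Bei} shows that the supremum of $\cE_k(W)$ over all such $W$ is always infinite. When $[\omega]$ is a multiple of a rational class and $c_1\cdot[\omega]\leq0$, he finds a single Liouville domain in $X$ with infinite capacities \cite[Theorem B]{Bei}. For the remaining, {\bf $c_1$-positive}, case he proposes the following.

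\begin{conjecture}[\cite{Bei} conjecture 1.2]\label{conj}
If $c_1\cdot[\omega]>0$, then every Liouville domain $W$ symplectically embedded in $X$ has $\cE_k(W)<\infty$ for all $k$.
\end{conjecture}

As explained in \cite{Bei}, the case of a Weinstein domain follows by combining work of Mark--Tosun \cite{MT} and of G.~Chen.

Our bound is stated using the capacities of \cite{LN}. For an $\omega$-tamed almost complex structure $J$, Li and Ning call $(X,\omega,J)$ a {\bf tamed triple}. When $b_2^+(X)=1$, their {\bf $k$-th tamed capacity} is
$$f_k(X,\omega,J)=\inf\{\omega(A)\,|\,A\in H_2(X;\ZZ)\text{ is }J\text{-nef},\ ind(A)\geq2k\},$$
where $ind(A)=A^2+c_1(A)$, and $J$-nef means pairing non-negatively with every $J$-holomorphic curve. They prove \cite[proposition 1.3]{LN} that
\begin{equation}\label{eq:LN}
\lim_{k\to\infty}\frac{f_k(X,\omega,J)^2}{k}=2[\omega]^2.
\end{equation}
Our argument resembles theirs in the sense that a capacity is controlled by the area of an integral class of large index, and that suitable classes can be found among the lattice points in a thin cone around the ray of $[\omega]$. Both taming and $c_1$-positivity are open conditions, so nothing is lost by leaving the ray. We carry this out in the relative cohomology of $X\setminus W$, and obtain the following.

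\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:intromain}
Let $(X,\omega,J)$ be a tamed triple with $c_1\cdot[\omega]>0$, and let $W\subset X$ be a weak Liouville domain. There is an integer $N\geq0$ such that
$$\cE_k(W)\leq f_{k+N}(X,\omega,J)<\infty\qquad\text{for all }k\geq1.$$
In particular, conjecture \ref{conj} holds.
\end{theorem}

Here $[\omega]$ is an arbitrary real class, and neither $W$ nor $\partial W$ needs to be connected. For star-shaped domains in smooth rational surfaces, Chaidez and Wormleighton \cite{CW} prove the corresponding inequality for algebraic capacities with $N=0$. By \cite[Theorem A]{Bei}, no single $N$ works for all $W$. Combining theorem \ref{thm:intromain} with \cite{CGHR} and \cite[Theorem B]{Bei} gives the following.

\begin{corollary}
If $c_1\cdot[\omega]>0$, every Liouville domain $W\subset X$ satisfies the Weyl law $\lim_{k\to\infty}\cE_k(W)^2/k=2\int_W\omega^2$. If $[\omega]$ is a multiple of a rational class, then $c_1\cdot[\omega]>0$ if and only if all Liouville domains in $X$ have finite ECH capacities.
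\end{corollary}

To make use of a lattice point, we have to represent it by a surface which misses $W$. This is the main difficulty, and we resolve it in all dimensions. A {\bf cap} is a compact symplectic manifold $(Z,\omega)$ with a primitive $\lambda$ of $\omega$ near $\partial Z$ whose Liouville field points into $Z$. It has a relative class $[\omega,\lambda]\in H^2(Z,\partial Z;\RR)$.

\begin{theorem}[=Theorem \ref{thm:divisor}]\label{thm:introdivisor}
Let $(Z,\omega,\lambda)$ be a cap. For every rational class $a$ sufficiently close to $[\omega,\lambda]$, all sufficiently large and divisible multiples of $a$ are Poincar\'e dual to closed symplectic submanifolds in the interior of $Z$.
\end{theorem}

For closed manifolds this is Donaldson's theorem \cite{Don}. Hypersurfaces avoiding an isotropic submanifold were constructed in \cite{AGM}, and hypersurfaces avoiding a Weinstein domain, after a deformation, in \cite{MT}. Theorem \ref{thm:introdivisor} assumes nothing about what lies on the other side of $\partial Z$, and there need not be any filling. The new ingredient is a {\bf barrier}. This is an exactly holomorphic section on the collar which grows so steeply towards $\partial Z$ that adding it to a Donaldson section closes up the zero set. We refer to section \ref{section:comparison} for a more detailed account of earlier work.

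Finally, following \cite{LMY}, call a connected $4$-dimensional cap {\bf uniruled} if $c_1(Z)\cdot[\omega,\lambda]>0$.

\begin{theorem}[=Theorem \ref{thm:contact}+Corollary \ref{cor:rational}]
If a closed connected contact $3$-manifold has a uniruled cap, then its contact invariant lies in the image of $U^k$ for every $k$. This applies to every closed connected hypersurface of contact type in $S^2\times S^2$ or in $\CC\PP^2\#n\overline{\CC\PP}^2$ with $n\leq9$, for any symplectic form.
\end{theorem}

\section{Transversality along a hypersurface}\label{section:transversality}

We recall the part of Donaldson's theory that we need. The outcome, proposition \ref{prop:transverse}, is due to Donaldson \cite{Don} and Mohsen \cite{Moh}; see also \cite{IMP}. We include the local step, since we use two transversality conditions together and on a manifold with boundary.

In this section $(Z,\omega)$ is a compact symplectic $2n$-manifold, $J$ is a compatible almost complex structure, and $\mathcal L$ is a Hermitian line bundle with a unitary connection of curvature $-i\omega$. For sections of $\mathcal L^q$, all distances and operator norms refer to the metric $g_q=q\,\omega(\cdot,J\cdot)$.

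\begin{definition}
A sequence of sections $h_q$ of $\mathcal L^q$ is {\bf asymptotically holomorphic} if for some constant $C$,
$$|\nabla^jh_q|\leq C\quad(0\leq j\leq3),\qquad|\nabla^j\bar\partial h_q|\leq Cq^{-1/2}\quad(0\leq j\leq2).$$
Let $K$ be a compact subset of the interior of $Z$ and $D\subset TZ|_K$ a complex subbundle. A section $h$ is {\bf $\eta$-transverse along $D$} at $x\in K$ if
$$|h(x)|+\big|\partial h(x)|_{D_x}\big|\geq\eta.$$
\end{definition}

The next two lemmas are stated in the references for closed manifolds. Their proofs involve only sections supported in small balls centered on $K$, so they hold in our setting.

\begin{lemma}[\cite{Don} sections 2--3, \cite{Aur00} section 2]\label{lem:peak}
For $x\in K$ and a unitary frame of $T_xZ$, there are Darboux coordinates $z=(z_1,\dots,z_n)$ for $q\omega$, centered at $x$ and inducing that frame, and a section $\sigma_x$ of $\mathcal L^q$, with the following properties uniformly in $x$ and in large $q$.
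\begin{itemize}
\item The sections $\sigma_x,z_1\sigma_x,\dots,z_n\sigma_x$ are asymptotically holomorphic with Gaussian decay away from $x$, and $|\sigma_x|$ is bounded below on $\{|z|\leq3\}$.
\item If $h_q$ is asymptotically holomorphic, then on $\{|z|\leq2\}$ the function $h_q/\sigma_x$ is $O(q^{-1/2})$-close in $C^1$ to a uniformly bounded holomorphic function.
\end{itemize}
\end{lemma}

\begin{lemma}[\cite{Don} section 3, \cite{Aur00} proposition 3]\label{lem:global}
Suppose there are $r,p>0$ with the following property. Given an asymptotically holomorphic sequence $h_q$, a sufficiently small $\delta>0$, a sufficiently large $q$ and any $x\in K$, one can add to $h_q$ a combination of $\sigma_x,z_1\sigma_x,\dots,z_n\sigma_x$ with coefficients at most $\delta$, so that the sum is $\delta|\log\delta|^{-p}$-transverse along $D$ on $K\cap B(x,r)$. The thresholds for $\delta$ and $q$ should depend on $h_q$ only through its bounds.

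Then every asymptotically holomorphic sequence has an arbitrarily $C^1$-small asymptotically holomorphic perturbation which is $\eta$-transverse along $D$ on all of $K$, for some $\eta>0$ and all large $q$.
\end{lemma}

For the local step we perturb by affine functions, as in \cite{Aur02}.

\begin{lemma}\label{lem:local}
Let $m\leq n$ and let $V\subset\CC^n$ be a real subspace with $\dim_\RR V\leq2m+1$. There is $p$ such that the following holds for all small $\delta>0$. If $u$ is holomorphic on $\{|z|<2\}$ and $|u|\leq1$, then there is $w\in\CC^{m+1}$ with $|w|\leq\delta$ for which $\tilde u=u-w_0-\sum_{j=1}^mw_jz_j$ satisfies
$$|\tilde u|+\sum_{j=1}^m|\partial_j\tilde u|\geq\delta|\log\delta|^{-p}\qquad\text{on }V\cap\{|z|\leq1\}.$$
\end{lemma}

\begin{proof}
All constants in this proof depend only on $n$. Put
$$F=\Big(u-\sum_{j\leq m}z_j\partial_ju,\ \partial_1u,\dots,\partial_mu\Big).$$
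The same expression for $\tilde u$ equals $F-w$. So it suffices to find $w$ far from $F(V\cap\{|z|\leq1\})$.

By the Cauchy estimates, a Taylor polynomial $F_d$ of degree $d=O(|\log\delta|)$ is within $\delta^2$ of $F$ on $\{|z|\leq1\}$. Write $\ell=2m+2$. The real polynomials of degree at most $\Delta$ on $\CC^{m+1}=\RR^\ell$ form a space of dimension at least $\Delta^\ell/\ell!$. Their pullbacks by $F_d|_V$ lie in a space of dimension at most $(d\Delta+1)^{\ell-1}$. Hence, for some $\Delta=O(d^{\ell-1})$, a non-zero polynomial $P$ of degree at most $\Delta$ vanishes on $F_d(V)$.

Let $Q$ be a cube inscribed in $\{|w|\leq\delta\}$. Markov's inequality gives $|\nabla P|\leq C\Delta^2\delta^{-1}\max_Q|P|$ on $Q$. Thus $P$ has no zero in $Q$ within distance $c\delta/\Delta^2$ of a point where $\max_Q|P|$ is attained. This part of $Q$ contains a ball of radius $c'\delta/\Delta^2$. Its center $w$ has distance at least $c'\delta/\Delta^2-\delta^2$ from $F(V\cap\{|z|\leq1\})$, which proves the lemma.
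\end{proof}

\begin{prop}\label{prop:transverse}
Let $K$ be a compact subset and $Y$ a closed real hypersurface in the interior of $Z$, and put $\xi=TY\cap JTY$. There are $\eta>0$ and an asymptotically holomorphic sequence $h_q$ which, for all large $q$, is $\eta$-transverse along $TZ$ on $K$ and $\eta$-transverse along $\xi$ on $Y$.
\end{prop}

\begin{proof}
We check the hypothesis of lemma \ref{lem:global} for $(Y,\xi)$. At $x\in Y$, choose the frame so that $T_xY=V:=\{\operatorname{Im}z_n=0\}$ and $\xi_x=\{z_n=0\}$. On $\{|z|\leq1\}$, the hypersurface $Y$ is $O(q^{-1/2})$-close to $V$, and $\xi$ is $O(q^{-1/2})$-close to the constant distribution $\CC^{n-1}\times\{0\}$. Apply lemma \ref{lem:local} with $m=n-1$ to a fixed multiple of the holomorphic function given by lemma \ref{lem:peak}. Multiplying by $\sigma_x$ changes the transversality estimate by a bounded factor, which is absorbed by increasing $p$. For fixed $\delta$, the errors $O(q^{-1/2})$ are negligible once $q$ is large.

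The hypothesis for $(K,TZ)$ is checked in the same way, with $V=\CC^n$ and $m=n$. Now apply lemma \ref{lem:global} to the zero sequence and $(Y,\xi)$. Then apply it to the result and $(K,TZ)$, with a perturbation small enough to retain half of the first estimate.
\end{proof}

\section{Divisors in symplectic caps}

\subsection{The relative class}\label{section:relative}

Let $(Z,\omega,\lambda)$ be a cap. The Liouville flow gives a collar $[-2t_0,2t_0]\times Y$, with $0<t_0<\frac12$, on which
$$\lambda=e^t\alpha,\qquad\partial Z=\{-2t_0\}\times Y.$$
Here $\alpha$ is a contact form on $Y$, with Reeb field $R$ and contact structure $\xi$. Let $\beta$ be a function equal to $1$ on this collar and supported in a slightly larger one. The class $[\omega,\lambda]\in H^2(Z,\partial Z;\RR)$ is by definition represented by $\omega-d(\beta\lambda)$.

Throughout this section $J$ is an $\omega$-compatible almost complex structure such that $J\partial_t=R$ and $J\xi=\xi$ on the collar.

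Suppose for the moment that $[\omega,\lambda]/2\pi$ lifts to an integral class. Then $-i(\omega-d(\beta\lambda))$ is the curvature of a unitary connection on a line bundle $\mathcal L$ which has a parallel unit section $\mathbf e$ over the collar. Add $-i\beta\lambda$ to this connection. The new connection has curvature $-i\omega$, and
$$\nabla\mathbf e=-i\lambda\otimes\mathbf e\quad\text{on the collar.}$$
The relative Chern class $c_1(\mathcal L,\mathbf e)$ is a lift of $[\omega,\lambda]/2\pi$.

\subsection{The barrier}

Choose a cutoff $\chi(t)$ which equals $1$ for $t\leq t_0$ and vanishes near $t=2t_0$. We define the {\bf barrier} to be the section
$$b_q:=\chi(t)\exp\big(q(1-e^t)\big)\,\mathbf e^{\otimes q}$$
of $\mathcal L^q$, extended by zero outside the collar.

\begin{lemma}\label{lem:barrier}
On $\{t\leq t_0\}$ we have
$$\bar\partial b_q=0,\qquad\nabla b_q|_\xi=0,\qquad\tfrac12q^{1/2}|b_q|\leq|\nabla b_q|\leq2q^{1/2}|b_q|.$$
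On the rest of $Z$ we have $|b_q|+|\nabla b_q|=O(e^{-cq})$ for some $c>0$.
\end{lemma}

\begin{proof}
On $\{t\leq t_0\}$,
$$\nabla b_q=-qe^t(dt+i\alpha)\otimes b_q.$$
The form $dt+i\alpha$ is complex linear, vanishes on $\xi$, and has $g_q$-norm $(qe^t)^{-1/2}$. Since $\frac14\leq e^t\leq4$, the first three claims follow. The last claim holds because $1-e^t\leq1-e^{t_0}<0$ for $t\geq t_0$.
\end{proof}

The barrier is not asymptotically holomorphic in the sense of section \ref{section:transversality}, since neither it nor its derivative is bounded. What saves the construction is that its large derivative has no component along $\xi$.

\begin{prop}\label{prop:zero}
Take $K=Z\setminus\{t<-t_0\}$, and let $h_q$ be given by proposition \ref{prop:transverse} for $K$ and $\{0\}\times Y$. For large $q$, the zero set $\Sigma_q$ of
$$s_q:=h_q+b_q$$
is a closed symplectic submanifold in the interior of $Z$, Poincar\'e dual to $q\,c_1(\mathcal L,\mathbf e)$. Its tangent spaces are $O(q^{-1/2})$-close to $J$-complex hyperplanes.
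\end{prop}

\begin{proof}
We drop the subscript $q$. Let $C$ and $\eta\leq1$ be the constants of $h$. On $\{t\leq-t_0\}$ we have $|b|>C\geq|h|$ for large $q$. So $s$ has no zeros there, and is homotopic there to $\mathbf e^{\otimes q}$ through nowhere vanishing sections. By lemma \ref{lem:barrier}, $|\bar\partial s|=O(q^{-1/2})$ on all of $Z$. We claim that
\begin{equation}\label{eq:claim}
|\partial s(x)|\geq\eta/2\qquad\text{whenever }s(x)=0.
\end{equation}

Such a point $x$ lies in $K$. Put $\kappa=q^{1/2}|b(x)|=q^{1/2}|h(x)|$. There are three cases.
\begin{itemize}
\item $\kappa\geq2(C+1)$. Then $x\in\{t\leq t_0\}$, and the barrier dominates:
$$|\partial s|\geq|\partial b|-|\partial h|\geq\kappa/2-C\geq1.$$

\item $\kappa\leq\eta/8$. Then $|h(x)|=o(1)$, so transversality along $TZ$ gives $|\partial h(x)|\geq\eta-o(1)$. On the other hand, $|\partial b(x)|\leq2\kappa+o(1)\leq\eta/4+o(1)$. Hence $|\partial s(x)|\geq3\eta/4-o(1)$.

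\item $\eta/8<\kappa<2(C+1)$. Then $x=(t,y)$ lies in $\{t\leq t_0\}$, and
$$q(1-e^t)=\log(\kappa q^{-1/2})=O(\log q).$$
So $|t|=O(q^{-1}\log q)$, and the segment from $x$ to $(0,y)$ has $g_q$-length $O(q^{-1/2}\log q)=o(1)$. The function $|h|+|\partial h|_\xi|$ is uniformly Lipschitz for $g_q$, by the bounds on $\nabla h$ and $\nabla^2h$, and it is at least $\eta$ at $(0,y)$. Since $|h(x)|=o(1)$, we get $|\partial h(x)|_\xi|\geq\eta-o(1)$. But $\partial b|_\xi=0$, so
$$|\partial s(x)|\geq\big|\partial s(x)|_\xi\big|\geq\eta-o(1).$$
\end{itemize}
The terms $o(1)$ are uniform in $x$, so \eqref{eq:claim} holds for large $q$.

Thus $|\bar\partial s|/|\partial s|=O(q^{-1/2})$ along $\Sigma$. It follows that $s$ vanishes transversally, and that $T\Sigma=\ker\nabla s$ is $O(q^{-1/2})$-close to the complex hyperplane $\ker\partial s$. Hence $\Sigma$ is symplectic, and its symplectic orientation is its orientation as a zero set. Its class is dual to the relative Euler class of $(\mathcal L^q,\mathbf e^{\otimes q})$.
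\end{proof}

\begin{rmk}
Here is the picture behind the proof. Restricted to $Y$, the section $h_q$ is of the kind used by Giroux and Mohsen to construct supporting open books \cite{Gir}. The hypersurface $\{h_q=0\}$ reaches $Y$ along the binding. The barrier discards everything beyond $Y$ and closes up the hypersurface with a page.
\end{rmk}

\subsection{Lattice points near the ray}

We now drop the integrality assumption.

\begin{theorem}\label{thm:divisor}
Let $(Z,\omega,\lambda)$ be a cap. There is a neighborhood $\mathcal U$ of $[\omega,\lambda]$ in $H^2(Z,\partial Z;\RR)$ such that for every rational $a\in\mathcal U$ the following hold.
\begin{enumerate}
\item There is a symplectic form $\omega_a$, equal to $\omega$ on the collar and joined to it by a path of symplectic forms, with $[\omega_a,\lambda]=a$.
\item For all sufficiently large and divisible $q$, the class $qa$ is Poincar\'e dual to a closed submanifold in the interior of $Z$ which is symplectic for both $\omega_a$ and $\omega$.
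\end{enumerate}
\end{theorem}

\begin{proof}
Represent a basis of $H^2(Z,\partial Z;\RR)$ by closed forms $\nu_i$ which vanish on the collar. For small coefficients $x_i$, the form $\omega_a=\omega+\sum x_i\nu_i$ is symplectic, and the classes $a=[\omega_a,\lambda]$ fill a convex neighborhood $\mathcal U$ of $[\omega,\lambda]$. Choose $\omega_a$-compatible structures $J_a$ which depend continuously on $a$, agree with $J$ on the collar, and equal $J$ when $a=[\omega,\lambda]$. After shrinking $\mathcal U$, every $J_a$ is tamed by $\omega$.

For rational $a$, choose a positive integer $q_0$ with $q_0a$ integral, and apply proposition \ref{prop:zero} to $(2\pi q_0\omega_a,J_a)$. We get $\omega_a$-symplectic submanifolds dual to all large multiples of $q_0a$, whose tangent spaces approach $J_a$-complex hyperplanes. Since $\omega$ tames $J_a$, it is nondegenerate on every such hyperplane, and therefore on all sufficiently close subspaces.
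\end{proof}

\section{Finiteness}

From now on we work in dimension four, with $\ZZ/2$ coefficients for all Floer groups.

\subsection{Index versus area on a circle bundle}\label{section:circle}

Let $\Sigma$ be a closed connected symplectic surface in a symplectic $4$-manifold. Suppose that it has genus $g$, area $\mathsf a$ and class $A$, with $e:=A^2>0$. By the adjunction formula, $c_1(A)=e+2-2g$, so
\begin{equation}\label{eq:ind}
ind(mA)=m^2e+m(e+2-2g).
\end{equation}

By the symplectic neighborhood theorem, $\Sigma$ has a disk bundle neighborhood $\{\rho\leq\rho_0\}$ with
$$\omega=d\big((\rho-\mathsf a/e)\vartheta\big)\quad\text{away from }\Sigma.$$
Here $\rho$ is the area coordinate on the fibers, $\rho_0<\mathsf a/e$ is as small as we like, and $\vartheta$ is a connection form with period $1$ on the fibers and $d\vartheta=-(e/\mathsf a)\,\omega|_\Sigma$. The hypersurface $Y_\Sigma=\{\rho=\rho_0\}$ is a convex boundary for the complement of the neighborhood. Its contact form $\alpha_\Sigma=(\rho_0-\mathsf a/e)\vartheta$ makes it a prequantization bundle of Euler number $-e$, whose fibers have action $T<\mathsf a/e$.

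We use the following known facts.
\begin{enumerate}
\item[(a)] The numbers $c_k(Y,\alpha)$ scale linearly with $\alpha$ and are monotone under multiplying $\alpha$ by a function $\geq1$. If a weak Liouville domain $W$ embeds in the interior of a weak Liouville domain $M$, then $\cE_k(W)\leq\cE_k(M)$ \cite{Hut}.

\item[(b)] There is a $U$-equivariant isomorphism $ECH(Y,\xi,0)\cong HF^+(-Y,\mathfrak s_\xi)$ \cite{Tau10,KLT}.

\item[(c)] If $e\geq\max\{1,2g-1\}$, then $U$ is surjective on $HF^+$ of the circle bundle of Euler number $e$ over a surface of genus $g$, in every torsion spin$^c$ structure \cite[section 9]{OS04}, \cite[section 5]{OS08}. Indeed, this bundle is a large surgery on the Borromean knot. The complex $CFK^\infty$ of that knot has zero differential, and the large surgery formula expresses $HF^+$ as a quotient of it.

\item[(d)] For every $L$, there are arbitrarily small nondegenerate perturbations of $\alpha_\Sigma$ whose Reeb orbits of action less than $L$ are covers of the fibers over the critical points of a perfect Morse function on $\Sigma$. A null-homologous ECH generator made of these fibers has total multiplicity $de$ for an integer $d\geq0$, and its ECH index is
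$$I=d^2e+d(2-2g)+m_+-m_-,$$
where $m_\pm$ are the multiplicities of the fibers over the maximum and the minimum \cite{NW}.
\end{enumerate}

\begin{prop}\label{prop:circle}
Assume $c_1(A)>0$. Then $U$ is surjective on $ECH(Y_\Sigma,\alpha_\Sigma,0)$. Moreover, for positive integers $k$ and $m$,
$$ind(mA)\geq2(k+g)\quad\Longrightarrow\quad c_k(Y_\Sigma,\alpha_\Sigma)\leq\omega(mA).$$
\end{prop}

\begin{proof}
The assumption says that $e\geq2g-1$. The contact structure is pulled back from $T\Sigma$, so its Chern class is torsion. Facts (b) and (c) give surjectivity of $U$. Hence $[\varnothing]$ is in the image of $U^k$, and $c_k(Y_\Sigma,\alpha_\Sigma)$ is finite.

Fix $L>c_k(Y_\Sigma,\alpha_\Sigma)$. For a small perturbation as in (d), fact (a) shows that $c_k$ is still less than $L$. So there are chains $x$ and $y$ of action less than $L$ with
$$\partial x=0,\qquad U^kx=\varnothing+\partial y.$$
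Taking homogeneous parts, we may assume that $x$ has index $2k$ and $y$ has index $1$. Consider a generator of total multiplicity $de$ which appears in $x$ or $y$. Since $m_+-m_-\geq-de$, fact (d) and \eqref{eq:ind} give
$$2k\geq I\geq d^2e+d(2-2g)-de=ind((d-1)A)+2-2g.$$
Thus $ind((d-1)A)<2(k+g)\leq ind(mA)$. Because $c_1(A)>0$, the function $j\mapsto ind(jA)$ is increasing for $j\geq0$, and we conclude that $d\leq m$.

Therefore $x$ and $y$ have action at most $meT+o(1)$ as the perturbation tends to zero. It follows that $c_k(Y_\Sigma,\alpha_\Sigma)\leq meT<m\mathsf a$.
\end{proof}

\subsection{Proof of finiteness}

Let $(X,\omega)$ be closed and connected, and let $W\subset X$ be a weak Liouville domain. The contact form on $\partial W$ extends to a primitive $\lambda$ of $\omega$ near $\partial W$, which makes $Z=X\setminus\operatorname{int}W$ a cap. Write
$$j:H^2(Z,\partial Z;\RR)\to H^2(X;\RR)$$
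for extension by zero. It sends rational classes to rational classes.

\begin{lemma}\label{lem:class}
If $b_2^+(X)=1$, then $j[\omega,\lambda]=[\omega]$.
\end{lemma}

\begin{proof}
Let $\mu$ be a primitive of $\omega$ on a neighborhood of $W$, and let $\beta$ be a cutoff which equals $1$ near $W$ and is supported in that neighborhood. Then $[\omega]$ is represented by $\omega-d(\beta\mu)$, which vanishes near $W$. Hence $v=[\omega]-j[\omega,\lambda]$ is represented by $d\beta\wedge(\lambda-\mu)$, where $\lambda-\mu$ is a closed $1$-form on the collar.

This representative has square zero. It is also exact with support in the collar after wedging with $\omega=d\lambda$. So $v^2=0$ and $v\cdot[\omega]=0$. Since $b_2^+=1$, the orthogonal complement of $[\omega]$ is negative definite, and $v=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $(X,\omega,J)$ be a tamed triple with $c_1\cdot[\omega]>0$, and let $W\subset X$ be a weak Liouville domain. Then $\cE_k(W)<\infty$ for all $k$, and $\cE_k(W)<f_k(X,\omega,J)$ for all large $k$. There is an integer $N\geq0$ such that $\cE_k(W)\leq f_{k+N}(X,\omega,J)<\infty$ for all $k\geq1$.
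\end{theorem}

\begin{proof}
By Taubes \cite{Tau95}, $c_1\cdot[\omega]>0$ forces $b_2^+(X)=1$. Let $\mathcal U$ be the neighborhood given by theorem \ref{thm:divisor} for $Z$. For small $\delta>0$, the class $(1-\delta)[\omega,\lambda]$ lies in $\mathcal U$. By lemma \ref{lem:class}, a rational class $a\in\mathcal U$ sufficiently close to it satisfies
\begin{equation}\label{eq:choice}
c_1\cdot ja>0,\qquad(ja)^2<[\omega]^2.
\end{equation}
Extend $\omega_a$ by $\omega$ over $W$. This gives a symplectic form $\omega'$ on $X$ with the same first Chern class as $\omega$, and
$$[\omega']=[\omega]+j\big(a-[\omega,\lambda]\big)=ja.$$

Theorem \ref{thm:divisor} provides a closed $\omega'$-symplectic surface $\Sigma\subset X\setminus W$ whose class $A$ is dual to $q[\omega']$. Each component $\Sigma_i$ has
$$\Sigma_i^2=\Sigma_i\cdot\Sigma=q\,\omega'(\Sigma_i)>0.$$
Two disjoint components would contradict $b_2^+=1$, so $\Sigma$ is connected. Let $g$ be its genus. By \eqref{eq:choice}, $c_1(A)>0$.

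Remove from $X$ a neighborhood of $\Sigma$ as in section \ref{section:circle}, small enough to miss $W$. Since $q[\omega']$ is dual to $\Sigma$, the form $\omega'$ is exact on the remaining manifold $M$. So $(M,\omega')$ is a weak Liouville domain with boundary $(Y_\Sigma,\alpha_\Sigma)$, and it contains $(W,\omega)$ in its interior. Fact (a) and proposition \ref{prop:circle} give
\begin{equation}\label{eq:bound}
\cE_k(W)\leq\min\{\omega'(mA)\,|\,m\geq1,\ ind(mA)\geq2(k+g)\}<\infty.
\end{equation}

The minimizing $m$ satisfies $(mA)^2=2k+O(\sqrt k)$. Also $\omega'(mA)^2=[\omega']^2\,(mA)^2$, because $A$ is proportional to the dual of $[\omega']$. Together with \eqref{eq:choice} and \eqref{eq:LN}, this yields
$$\limsup_{k\to\infty}\frac{\cE_k(W)^2}{k}\leq2[\omega']^2<2[\omega]^2=\lim_{k\to\infty}\frac{f_k(X,\omega,J)^2}{k}.$$
So there is $N$ such that $\cE_k(W)<f_k(X,\omega,J)$ for all $k\geq N$. Both sequences are nondecreasing, and the $f_k$ are finite by \eqref{eq:LN}. Hence
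$$\cE_k(W)\leq\cE_{k+N}(W)<f_{k+N}(X,\omega,J)<\infty\qquad\text{for all }k\geq1.\qedhere$$
\end{proof}

\begin{rmk}\label{rmk:boundary}
The proof reaches part of the boundary of the $c_1$-positive cone. Suppose that $b_2^+(X)=1$ and $c_1\cdot[\omega]=0$, and that $c_1$ restricts to a non-zero class in $H^2(Z;\RR)$. By Lefschetz duality, the functional $a\mapsto c_1\cdot ja$ is non-zero. It vanishes at $(1-\delta)[\omega,\lambda]$, so there are still rational classes arbitrarily close to this point which satisfy \eqref{eq:choice}. The conclusions of theorem \ref{thm:main} therefore hold for $W$.
\end{rmk}

\subsection{Comparison with the Weinstein counterpart}\label{section:comparison}

The strategy of enclosing a domain in the complement of a symplectic surface, and then using the Floer homology of the circle bundle, is not ours. Mark and Tosun \cite{MT} use it for Weinstein domains in positive rational surfaces, and according to \cite{Bei} its ECH form is due to G.~Chen. Fact (c) is the same input as in that strategy. What was missing for conjecture \ref{conj} was the surface.

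The construction of \cite{AGM} keeps a section away from zero along an isotropic submanifold. The core of a Weinstein domain is a union of isotropic cells, whereas the core of a general Liouville domain can be three-dimensional. The barrier lives on the collar, so the core plays no role in our argument.

Caps containing a closed symplectic surface dual to a multiple of the relative class are the Donaldson caps of \cite{LM}. In that language, theorem \ref{thm:divisor} says that every cap with rational relative class is a Donaldson cap. We recall this question also arising in connection with the caps of \cite{CE}, but we know of no complete proof in the literature.

Our results do not settle the converse of conjecture \ref{conj} for irrational classes, which Beiner expects to hold.

\begin{question}
If $c_1\cdot[\omega]\leq0$ and $[\omega]$ is not a multiple of a rational class, does $X$ contain a Liouville domain with infinite ECH capacities?
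\end{question}

\section{Relation with the contact invariant}

So far the cap has been the complement of an exact domain. We now remove this assumption, and allow the contact manifold to have no filling at all.

Taubes \cite{Tau10} identifies $ECH(Y,\xi,0)$ with the `to' version of the monopole Floer homology of $(-Y,\mathfrak s_\xi)$. This identification respects $U$ and takes $[\varnothing]$ to the contact invariant $c(\xi)$. We rely on the following naturality result.

\begin{lemma}[\cite{Ech}]\label{lem:natural}
Consider a connected strong symplectic cobordism with connected concave end $(Y,\xi)$ and connected convex end $(Y',\xi')$. The induced map from the monopole Floer homology of $-Y'$ to that of $-Y$, in the canonical spin$^c$ structure, takes $c(\xi')$ to $c(\xi)$.
\end{lemma}

\begin{theorem}\label{thm:contact}
If a closed connected contact $3$-manifold $(Y,\xi)$ has a uniruled cap, then $c(\xi)$ lies in the image of $U^k$ for every $k$. Equivalently, $c_k(Y,\alpha)<\infty$ for every $k$ and every contact form $\alpha$ for $\xi$.
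\end{theorem}

\begin{proof}
Let $(Z,\omega,\lambda)$ be the cap, and choose a rational $a\in\mathcal U$ with $c_1(Z)\cdot a>0$. Theorem \ref{thm:divisor} gives a closed $\omega_a$-symplectic surface in $Z$ dual to $qa$. As before, each of its components has positive square. Since $c_1(Z)\cdot a>0$, some component $\Sigma$ has $c_1([\Sigma])>0$.

Removing a neighborhood of this component leaves a connected strong symplectic cobordism with concave end $(Y,\xi)$ and convex end $Y_\Sigma$. By proposition \ref{prop:circle}, the contact invariant of $Y_\Sigma$ lies in the image of $U^k$. Cobordism maps commute with $U$, so lemma \ref{lem:natural} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:rational}
Let $X$ be $S^2\times S^2$ or $\CC\PP^2\#n\overline{\CC\PP}^2$ with $n\leq9$, equipped with any symplectic form $\omega$. For every closed connected hypersurface $(Y,\xi)$ of contact type in $X$, the invariant $c(\xi)$ lies in the image of $U^k$ for all $k$.
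\end{corollary}

\begin{proof}
Since $X$ is simply connected, $Y$ separates, and one side of it is a cap $Z$. Choose a nondecreasing function $\psi(t)$ on the collar which vanishes near $\partial Z$ and equals $e^t$ near the other end. The class $z=j[\omega,\lambda]$ is represented by the form $\tilde\omega$ which equals $d(\psi\alpha)$ on the collar, $\omega$ on the rest of $Z$, and $0$ outside $Z$. On the collar,
$$\tilde\omega^2=2\psi\psi'\,dt\wedge\alpha\wedge d\alpha\geq0,\qquad\tilde\omega\wedge\omega=e^t(\psi+\psi')\,dt\wedge\alpha\wedge d\alpha\geq0.$$
Hence $z^2>0$ and $z\cdot[\omega]>0$.

On these manifolds $c_1^2\geq0$, and every symplectic form is $c_1$-positive (see \cite[section 1]{LN}). Thus $c_1$ is a non-zero class in the closed forward cone, while $z$ lies in the open forward cone. The light cone lemma gives $c_1\cdot z>0$. So $Z$ is uniruled, and theorem \ref{thm:contact} applies.
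\end{proof}

\end{document}
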